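\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ddc}{dd^c}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\Har}{\operatorname{Har}}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\mean}[1]{\int_{\partial\DD}#1\,d\nu}

\title[Plurigenera of K\"ahler families]{A short proof of the invariance
of plurigenera\\ for smooth K\"ahler families}
\author{Claude}
\date{Autonomous unpublished manuscript}

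\begin{document}

\begin{abstract}
We give a short proof of the theorem of Li, P\u aun, Wang and Zhou that
plurigenera are constant in a smooth proper family over the disc with
K\"ahler total space. The metric needed for $L^2$ extension is obtained
by minimizing twice over holomorphic discs in the family itself. We use
no minimal model program, no orbifolds, and no estimates for degenerate
Monge--Amp\`ere equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Throughout, $(X,\omega)$ is a K\"ahler manifold and $p:X\to\Delta$ is a
proper holomorphic submersion onto the unit disc, with fibers $X_t$. Our
subject is the following conjecture of Siu.

\begin{conjecture}[{\cite[Conjecture 2.1]{Siu02b}}]\label{conj:Siu}
Each function $t\mapsto\dim H^0(X_t,mK_{X_t})$, $m\geq1$, is constant on
$\Delta$.
\end{conjecture}

For projective families this is Siu's theorem \cite{Siu98,Siu02a}, whose
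proof was shortened by P\u aun \cite{Pau07}. In the K\"ahler case, Levine
\cite{Lev83} and Cao--P\u aun \cite{CP20} obtained extension results
under conditions on the zeros of the section. Families with nef canonical
bundles were treated by P\u aun and by Deng--Ning--Wang--Zhou
\cite{DNWZ}; see also \cite{CRW}.

The conjecture was proved by Li--P\u aun--Wang--Zhou \cite{LPWZ}. They
combine the K\"ahler minimal model program of Hacon--Xie \cite{HX} with
$C^{1,1}$ regularity of envelopes, Bergman kernel asymptotics, and
uniform Monge--Amp\`ere estimates. The logarithmic versions of Liu--Wan
\cite{LW} and Hu--Liu \cite{HL} also rest on minimal models.
Qing--Zhou--Zhu \cite{QZZ} then proved a more general, twisted, extension
theorem by means of holomorphic discs. They first extend a weight from
the central fiber with a small loss of positivity, and afterwards make
the estimates uniform. Their first stage combines an index estimate for
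discs in orbifolds with $L^2$ extension on a modification of $X$ whose
central fiber may be non-reduced. The latter calls on adjoint ideals and
an injectivity theorem.

We give a simpler proof of the main theorem of \cite{LPWZ}.

\begin{theorem}[=Theorem~\ref{thm:final}]\label{thm:main}
For all $m\geq1$ and $t_0\in\Delta$, the restriction map
\[
H^0(X,mK_X)\longrightarrow H^0(X_{t_0},mK_{X_{t_0}})
\]
defined by the coordinate of $\Delta$ is surjective. In particular,
Conjecture~\ref{conj:Siu} is true.
\end{theorem}

Let $n$ be the dimension of the fibers, $\theta$ the curvature of the
metric that $\omega$ induces on $K_{X/\Delta}$, and put
\[
\theta_\eta=\theta+\eta\omega,\qquad X(r)=\{|p|<r\}.
\]
By the $L^2$ extension theorem, it is enough to find a $\theta$-psh
function near $X_0$ that is not too singular on $X_0$. We keep the
two-stage plan of \cite{QZZ}, with three ingredients:
\begin{itemize}
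\item A second variation estimate for holomorphic discs $f$ in $X$. At a
minimizing disc it bounds from below the quantity
$Q_\theta(f)=\int\log|\zeta|^{-2}f^*\theta$. Poletsky's theorem turns
such bounds into psh functions.
\item A maximum of three explicit functions, which inserts a logarithmic
pole at a point of $X_0$ into a weight that has already been extended.
\item A Perron envelope of \emph{smooth} supersolutions, which takes the
place of the singular K\"ahler--Einstein metrics.
\end{itemize}
The first two give the following statement.

\begin{theorem}\label{thm:weights}
Assume that $K_{X_0}$ is pseudoeffective. Let $0\leq\eta_0<\eta$ and
$r<1$. For every $\psi\in\PSH(X_0,\theta_{\eta_0})$ there is
$\Phi\in\PSH(X(r),\theta_\eta)$, bounded above, with $\Phi\geq\psi$ on
$X_0$.
\end{theorem}

The main simplification lies in the proof of this theorem, which runs as
follows. The assertion is clear for large $\eta$. Suppose that it holds
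for some $\eta$, and consider discs centered at a fixed general point
$x\in X_0$. We may assume that $p\circ f$ vanishes to high order, because
the substitution $\zeta\mapsto\zeta^d$ does not change $Q$. For such
discs the pole at $x$ gives
\[
Q_{\theta_\eta}(f)\geq\psi(x)+b\log(1+|f'(0)|^2)-C
\]
with a fixed $b>0$. For a suitable minimizing disc, the second variation
gives, up to a harmless term,
\[
Q_\theta(f)\geq-2n\log(1+|f'(0)|^2)-C.
\]
In a convex combination of these inequalities the derivative drops out,
and $\eta$ is reduced by a fixed factor. All of this takes place on $X$.
It needs no modification, no first variation formula or index estimate,
and no extension of sections.

In the second stage we let the center move in $X_0$. The same second
variation estimate then shows that a smooth supersolution on $X(r)$
dominates the subsolutions on $X_0$, with no additive constant. Yau's
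theorem supplies a subsolution of the right size, and we can let
$\eta\to0$.

Several ideas are borrowed. Extremal discs with an area penalty and a
reward for $|f'(0)|$, varied along boundary-unitary frames, come from
OpenAI's proof of Kobayashi's ampleness conjecture \cite{OAI}; see
\cite{Iwai}. The Green energy penalty and the estimate of its Levi form
are due to Li--Sun--Wang--Zhou \cite{LSWZ}. Moving centers, frames
unitary for an auxiliary metric, and a comparison of fiberwise masses are
used in \cite{QZZ}. Thus Section~\ref{sec:discs} is a condensed account
of known techniques, and we prove everything in it. The descent in $\eta$
imitates the induction of \cite{Siu02a,Pau07}, and deforming a disc with
fixed center imitates \cite{Mor79}. Section~\ref{sec:Perron} uses
standard viscosity arguments, as in \cite{EGZ}. The final normalization
and limit follow \cite{DNWZ,LPWZ}. What this paper contributes is the
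proof of Theorem~\ref{thm:weights} by insertion of a pole, and the
treatment of the second stage by smooth supersolutions. We do not reprove
the variation theorem of \cite{LPWZ} or the twisted theorem of
\cite{QZZ}.

Section~\ref{sec:classical} collects the results that we quote, all of
them published by 2018. Section~\ref{sec:discs} deals with discs, and
Section~\ref{sec:weights} proves Theorem~\ref{thm:weights}. The Perron
envelope is studied in Section~\ref{sec:Perron}, the metric is built in
Section~\ref{sec:metric}, and Theorem~\ref{thm:main} follows in
Section~\ref{sec:extension}.

\section{Notation and classical results}\label{sec:classical}

We may assume that $X$ is connected, that $n\geq1$, and that
$\int_{X_t}\omega^n=1$. We write $t$ also for the function $p$, and we
fix a diffeomorphism $X\simeq X_0\times\Delta$ over $\Delta$ that is the
identity on $X_0$. Let $\ddc=\frac{i}{2\pi}\partial\bar\partial$. Real
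$(1,1)$-forms are identified with Hermitian forms so that $\ddc u$
corresponds to $(u_{j\bar k})$. For a local holomorphic frame $(e_i)$ of
$T_{X/\Delta}$,
\[
\theta=\ddc\log|e_1\wedge\dots\wedge e_n|^2_\omega .
\]

For a Hermitian form $\gamma$, we denote by $\det\gamma$ the determinant
of its restriction to $T_{X/\Delta}$, relative to $\omega$. For a closed
positive $(1,1)$-current $T$ on a fiber, $\det T$ means $\det T_{ac}$,
where $T_{ac}$ is the absolutely continuous part. If $F\geq0$ is bounded
and measurable, the arithmetic--geometric mean inequality gives
\begin{equation}\label{eq:linear}
\det T\geq F\ \text{ a.e.}\quad\Longleftrightarrow\quad
T\wedge a^{n-1}\geq F^{1/n}\omega^n\ \text{ for all smooth $a>0$ with
$\det a=1$}.
\end{equation}

\subsection{Extension and regularization}

\begin{theorem}[{\cite[Theorem 1.1]{ZZ}; see also \cite{Cao}}]
\label{thm:OT}
Let $L$ be a holomorphic line bundle on $X(r)$ with a singular Hermitian
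metric of semipositive curvature. Every holomorphic section of
$(K_X+L)|_{X_0}$ that is square integrable for this metric extends
holomorphically to $X(r)$.
\end{theorem}

A quasi-psh function $u$ has \emph{analytic singularities} if there are a
coherent ideal $\mathcal I$ and $c>0$ such that $u$ is smooth off the
zeros of $\mathcal I$ and $u=c\log\sum|g_j|^2+O(1)$ for local generators
$g_j$ of $\mathcal I$. Then $e^u$ is continuous. On a relatively compact
open set, every pair $(\mathcal I,c)$ arises from such a function, by a
partition of unity \cite[Lemma 2.1]{DP}.

\begin{theorem}[{\cite[Proposition 3.7]{Dem92}}]\label{thm:reg}
Let $\alpha$ be a smooth closed real $(1,1)$-form on a K\"ahler manifold
$(Y,\omega)$, let $u\in\PSH(Y,\alpha)$, and let $Y'\Subset Y$ be open.
For every $\eps>0$ there is $u'\in\PSH(Y',\alpha+\eps\omega)$ with
analytic singularities and $u'\geq u$.
\end{theorem}

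The construction of $u'$ glues finitely many local approximations, so it
applies to $Y'\Subset Y$ exactly as to a compact manifold.

\begin{theorem}\label{thm:mass}
Let $Y$ be a compact K\"ahler manifold of dimension $n$.
\begin{enumerate}
\item \cite[Section 4]{Bou02} A closed positive current $T$ in a nef
class $a$ satisfies $\int_YT_{ac}^n\leq a^n$.
\item \cite{Yau} If $a$ is a K\"ahler class, every smooth positive volume
form of total mass $a^n$ equals $R^n$ for a K\"ahler form $R\in a$.
\end{enumerate}
\end{theorem}

\subsection{Holomorphic discs}

Let $\DD$ be the unit disc with coordinate $\zeta$, and $\nu$ the
normalized arc length on $\partial\DD$. Fix $r<1$. A \emph{disc} is a
holomorphic map $f:\DD\to X(r)$ of finite area
$A(f)=\int_\DD f^*\omega$. Its \emph{center} is $f(0)$. It is
\emph{closed} if it extends to a holomorphic map from a neighborhood of
$\overline\DD$ to $X(r)$. We write $f_\lambda(\zeta)=f(\lambda\zeta)$.
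For a smooth closed real $(1,1)$-form $\alpha$ on $X$, set
\[
Q_\alpha(f)=\int_\DD\log|\zeta|^{-2}\,f^*\alpha .
\]
Then
\begin{equation}\label{eq:shrink}
|Q_\alpha(f)-Q_\alpha(f_\lambda)|\leq C_\alpha A(f)\log(1/\lambda).
\end{equation}
If $u$ is $f^*\alpha$-subharmonic, Jensen's formula gives
\begin{equation}\label{eq:Jensen}
u(0)\leq Q_\alpha(f)+\liminf_{\lambda\to1}\mean{u(\lambda\zeta)}.
\end{equation}
It also gives $Q_\alpha(f)=\mean{u}-u(0)$ when $u$ is a bounded potential
of $f^*\alpha$ with radial limits almost everywhere. In particular, a
closed disc $g$ and the disc $g(\zeta^d)$ have the same $Q_\alpha$.

\begin{theorem}[{\cite{Pol,Ros}, \cite[Theorem 1.1]{Mag}}]
\label{thm:Poletsky}
The function
\[
V_\alpha(x)=\inf\{Q_\alpha(g):g\text{ is a closed disc with center }x\}
\leq0
\]
is $\alpha$-psh on $X(r)$ or identically $-\infty$.
\end{theorem}

\begin{theorem}[{Gromov compactness, \cite[Chapters 4 and 5]{MS}}]
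\label{thm:Gromov}\leavevmode
\begin{enumerate}
\item Discs of sufficiently small area satisfy $|f'(0)|^2\leq CA(f)$.
\item A sequence of discs $f_j$ of bounded area has a subsequence that
converges to a holomorphic map $f:\DD\to X$, locally uniformly off a
finite set $\Sigma$, with
$f_j^*\omega\to f^*\omega+\sum_{a\in\Sigma}m_a\delta_a$ and $m_a>0$. If
$0\in\Sigma$ and all $f_j$ have the same center $x$, then $x$ lies on one
of the bubbles, hence on a rational curve.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{For}}]\label{thm:chart}
Let $Z$ be a complex manifold with a holomorphic submersion onto a disc
containing $\overline\DD$. The image of a continuous section over
$\overline\DD$, holomorphic on $\DD$, has a Stein neighborhood that is
biholomorphic, over the base, to an open subset of $\CC\times\CC^n$ with
convex fibers. Here $n=\dim Z-1$.
\end{theorem}

After restriction to a disc slightly larger than $\DD$, this neighborhood
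is Stein and contractible. Smooth closed real $(1,1)$-forms therefore
have smooth potentials on it.

\begin{theorem}[\cite{WM}]\label{thm:WM}
Let $G$ be a continuous function on $\partial\DD$ with values in positive
definite Hermitian matrices. There is a bounded holomorphic matrix
function $\xi$ on $\DD$, with bounded inverse, such that $\xi^*G\xi=I$
almost everywhere on $\partial\DD$.
\end{theorem}

\section{Variations of holomorphic discs}\label{sec:discs}

We refer to the introduction for the sources of this section. The Green
potential and the energy of a disc $f$ are
\[
\rho_f(\zeta)=\int_\DD\log\Big|\frac{\zeta-a}{1-\bar a\zeta}\Big|^2
f^*\omega(a)\leq0,\qquad
E(f)=-\int_\DD\rho_f\,f^*\omega
=\frac1\pi\int_\DD|\partial_\zeta\rho_f|^2 .
\]
Integrals of functions over $\DD$ are taken for Lebesgue measure. Our
penalty is
\[
P(f)=A(f)+E(f).
\]
The energy rules out bubbles, and the area forces continuity at the
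boundary.

\begin{lemma}\label{lem:coercive}
Assume that $K_{X_0}$ is pseudoeffective. For almost every $x\in X_0$ and
every $\sigma>0$, there is $C_{x,\sigma}$ such that all discs with center
$x$ satisfy
\[
Q_\omega(f)+\log(1+|f'(0)|^2)\leq\sigma E(f)+C_{x,\sigma}.
\]
\end{lemma}

\begin{proof}
First, almost every $x\in X_0$ lies on no rational curve. Such a curve
$u:\PP^1\to X$ would lie in $X_0$. Apply Sard's theorem to the evaluation
maps of the countably many smooth strata of
$\operatorname{Hom}(\PP^1,X_0)$. It shows that, for $x$ outside a null
set, $u^*T_{X_0}$ is globally generated at a point, so that
$\deg u^*K_{X_0}\leq-2$. This is impossible if some $\theta$-psh function
on $X_0$ is finite at $x$.

Fix such an $x$, and let $M\geq1$. By Theorem~\ref{thm:Gromov}, every
sequence of discs with center $x$ and area at most $M$ has a subsequence
converging uniformly near $0$. So $Q_\omega$ and $|f'(0)|$ are bounded on
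these discs. For an arbitrary $f$ with center $x$, put
$a(\lambda)=A(f_\lambda)$. The mean of $\rho_f$ on $|\zeta|=\lambda$ has
derivative $2a(\lambda)/\lambda$. Hence, using the Cauchy--Schwarz
inequality for the second formula,
\[
Q_\omega(f)=2\int_0^1a(\lambda)\frac{d\lambda}{\lambda},\qquad
E(f)\geq2\int_0^1a(\lambda)^2\frac{d\lambda}{\lambda}.
\]
Let $\lambda\leq1$ be the largest radius with $a(\lambda)\leq M$. Then
$Q_\omega(f)\leq Q_\omega(f_\lambda)+E(f)/M$ and
$\log\lambda^{-2}\leq E(f)/M^2$. Since $f'(0)=f_\lambda'(0)/\lambda$, it
suffices to take $M\geq2/\sigma$.
\end{proof}

Fix a closed disc $g$ with center in $X_0$. A \emph{competitor} is a disc
$f$ with $P(f)<\infty$ and $p\circ f=p\circ g_\lambda$ for some
$\lambda\in[0,1]$. We shall minimize
\[
J_\eps(f)=Q_\alpha(f)-R(f)+\eps P(f)
\]
over the competitors, in one of two settings.
\begin{itemize}
\item \emph{Fixed center.} We require $f(0)=g(0)$, and
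$R(f)=\delta\log(1+|f'(0)|^2)$ with $\delta>0$.
\item \emph{Free center.} Here $R(f)=u(f(0))$, where
$u:X_0\to[-\infty,\infty)$ is upper semicontinuous and finite at $g(0)$.
\end{itemize}

\begin{lemma}\label{lem:minimizer}
Let $\eps>0$. If $J_{\eps/2}$ is bounded below, then $J_\eps$ has a
minimizer, and it extends continuously to a map $\overline\DD\to X(r)$.
\end{lemma}

\begin{proof}
All competitors lie in one compact subset of $X(r)$, and $P$ is bounded
along a minimizing sequence. The Green kernel is infinite on the
diagonal, so the bound on $E$ prevents atoms in the limit of the area
measures. By Theorem~\ref{thm:Gromov}(2), a subsequence converges locally
uniformly to a disc $f$. Along this subsequence $Q_\alpha$ converges by
\eqref{eq:shrink}, while $P$ and $-R$ are lower semicontinuous. Thus $f$
is a competitor and a minimizer.

Now compare $f$ with the competitors $f_\lambda$. Green functions
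increase with the domain, so $E(f_\lambda)\leq E(f)$. Minimality and
\eqref{eq:shrink} then give $A(f)-A(f_\lambda)=O(1-\lambda)$. Apply
Theorem~\ref{thm:Gromov}(1) on the disc of center $\zeta$ and radius
$1-|\zeta|$. We obtain $|f'(\zeta)|=O((1-|\zeta|)^{-1/2})$, so
$f_\lambda$ converges uniformly on $\overline\DD$ as $\lambda\to1$.
\end{proof}

For a function of $w\in\CC^n$, let $\Box$ denote
$\sum_i\partial_{w_i}\partial_{\bar w_i}$ evaluated at $w=0$.

\begin{lemma}\label{lem:variation}
Let $H$ be a smooth Hermitian metric on $T_{X/\Delta}$ such that
$\alpha\leq H$ on $T_{X/\Delta}$ over $X(r)$. Let $f$ be a minimizer as
above. Put $k=1$ if the center is fixed and $k=0$ if it is free. There
are a holomorphic frame $\xi_1,\dots,\xi_n$ of $f^*T_{X/\Delta}$ and a
holomorphic family of competitors $f^w$, for $w$ near $0\in\CC^n$, with
$f^0=f$ and $\partial_{w_i}f^w|_{w=0}=\zeta^k\xi_i$, such that
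$Q_\alpha(f^w)$ and $P(f^w)$ are smooth in $w$ and
\begin{align}
Q_\theta(f)&=-\log|\xi_1\wedge\dots\wedge\xi_n|_\omega^2(0)
-\mean{\log\det H(f)},\label{eq:frame}\\
\Box\,Q_\alpha(f^w)&\leq n-(1-k)\sum_i\alpha(\xi_i(0)),\label{eq:boxQ}\\
\Box\,P(f^w)&\leq C(1+A(f)).\label{eq:boxP}
\end{align}
The constant $C$ depends only on $H$, $\omega$ and $r$. If $k=1$, then
$(f^w)'(0)=f'(0)+\sum w_i\xi_i(0)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: construct the family.}
The function $p\circ f$ is holomorphic near $\overline\DD$. Apply
Theorem~\ref{thm:chart} to the graph of $f$ in
$Z=\{(\zeta,y):p(y)=p\circ f(\zeta)\}$. In the resulting coordinates
$(\zeta,z)$, the disc is a continuous map $z:\overline\DD\to\CC^n$ with
$z'\in L^2$. Theorem~\ref{thm:WM} provides a bounded holomorphic frame
$(\xi_i)$, with bounded dual frame, that is $H$-orthonormal almost
everywhere on $\partial\DD$. Define $f^w$ by
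\[
z^w(\zeta)=z(\zeta)+\zeta^k\sum_iw_i\xi_i(\zeta).
\]
Then $p\circ f^w=p\circ f$, and the last assertion of the lemma holds.

The function $\log|\xi_1\wedge\dots\wedge\xi_n|^2_\omega$ is a bounded
potential of $f^*\theta$ with boundary values $-\log\det H(f)$. This
proves \eqref{eq:frame}. Let $a$ be a potential of $\alpha$ in the chart.
Step 2 will show that $f^w$ has finite area, so that
\[
Q_\alpha(f^w)=\mean{a(\zeta,z^w(\zeta))}-a(0,z^w(0)).
\]
This is smooth in $w$. It gives \eqref{eq:boxQ}, because
$\alpha(\xi_i)\leq H(\xi_i)=1$ on $\partial\DD$.

\medskip
\noindent\textbf{Step 2: the area.}
Put $\rho=\rho_f$, $N=\sum_i|\zeta^k\xi_i|^2_\omega$ and
$\Lambda=\operatorname{tr}_H\omega$. Then $N=\Lambda\circ f$ on
$\partial\DD$. Let $\xi^*$ be a linear combination of the dual frame
whose coefficients form a constant unit vector. The curvature of $H$ is
bounded on $X(r)$, so $\log|\xi^*|_H^2+C\rho$ is subharmonic. It is
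bounded above and its boundary values are at most $0$, so it is
nonpositive. Hence the $H$-Gram matrix of $(\xi_i)$ is at least
$e^{C\rho}I$, and
\[
N\geq|\zeta|^2e^{C\rho}\,\Lambda\circ f
\geq\Lambda\circ f+C'(\rho+|\zeta|^2-1).
\]
The difference $\phi$ of the two outer terms is nonnegative, and its
circular means tend to $0$ at the boundary. The derivative of these means
thus has nonpositive lower limit, which says that
$\liminf_{\lambda\to1}\int_{|\zeta|<\lambda}\ddc\phi\leq0$. Since
$\ddc\Lambda$ is bounded on $X(r)$, we obtain
\begin{equation}\label{eq:area}
\liminf_{\lambda\to1}\int_{|\zeta|<\lambda}\ddc N\leq C''(1+A(f)).
\end{equation}
In the chart,
$N_{\zeta\bar\zeta}\geq c_f\sum|(\zeta^k\xi_i)'|^2-C_f(1+|z'|^2)$ with
$c_f>0$. So \eqref{eq:area} shows that $(\zeta^k\xi_i)'\in L^2$.

Let $u(\zeta,w)$ be the value at $(\zeta,z^w(\zeta))$ of a potential of
$\omega$. It is psh in $(\zeta,w)$, and $\Box u=N$. The maps $z$ and
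$\zeta^k\xi_i$ are bounded and have derivatives in $L^2$. Therefore
$w\mapsto u(\cdot,w)$ is smooth with values in $W^{1,2}\cap L^\infty$,
and $w\mapsto u_{\zeta\bar\zeta}(\cdot,w)$ is smooth with values in
$L^1$. It follows that $A(f^w)$ is finite and smooth in $w$, and that
$\Box A(f^w)=\int_\DD\ddc N\leq C''(1+A(f))$.

\medskip
\noindent\textbf{Step 3: the energy.}
Let $\Har$ denote harmonic extension of boundary values. The Green
potential of $f^w$ is $\rho=u-\Har u\in W_0^{1,2}$, so $E(f^w)$ is finite
and smooth in $w$. Below, $w$ stands for one of the variables $w_i$. For
$\phi\in W_0^{1,2}$, the functions $\phi_\zeta$ and $\phi_{\bar\zeta}$
have the same $L^2$ norm, and $\phi_\zeta$ is orthogonal to the
holomorphic $L^2$ functions. The first fact and an integration by parts
give
\[
E_{w\bar w}=\frac2\pi\int_\DD
\big(|\rho_{\zeta\bar w}|^2-\rho_{w\bar w}u_{\zeta\bar\zeta}\big).
\]
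The difference $u_{\zeta\bar w}-\rho_{\zeta\bar w}$ is holomorphic in
$\zeta$. So the second fact and the plurisubharmonicity of $u$ give
\[
\int_\DD|\rho_{\zeta\bar w}|^2\leq\int_\DD|u_{\zeta\bar w}|^2
\leq\int_\DD u_{w\bar w}u_{\zeta\bar\zeta}.
\]
Summing over the $n$ variables, we find
\[
\Box E(f^w)\leq2\int_\DD\Har(N)\,f^*\omega
\leq2A(f)\sup_{X(r)}\Lambda .
\]
Together with Step 2, this proves \eqref{eq:boxP}.
\end{proof}

\section{Extension of weights in adjoint classes}\label{sec:weights}

In this section we prove Theorem~\ref{thm:weights}. By
Theorem~\ref{thm:reg}, after increasing $\eta_0$ slightly, we may assume
that $\psi$ has analytic singularities. We normalize it by $\psi\leq0$.

Fix $r_0<1$. Call a number $\eta$ \emph{admissible} if the conclusion of
Theorem~\ref{thm:weights} holds for all $r<r_0$. Any number larger than
an admissible one is admissible. Large numbers are admissible: take a
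function on $X(r_0)$ with analytic singularities along the preimage in
$\OO_X$ of the ideal of $\psi$, with the same coefficient. Let $\eta_*$
be the infimum of the admissible numbers. We must show that
$\eta_*\leq\eta_0$, so suppose that $\eta_*>\eta_0$.

For $x\in X_0$, cut off $\log|y|^2$ in coordinates $y$ on $X$ centered at
$x$. Since $X_0$ is compact, this gives functions $\ell_x\leq0$ on $X$,
smooth off $x$, and a constant $C_1>0$ independent of $x$, with
\[
\ddc\ell_x\geq-C_1\omega,\qquad
|\ell_x-\log\operatorname{dist}(x,\cdot)^2|\leq C_1\ \text{ near }x.
\]
Set $b=(\eta_*-\eta_0)/C_1$. In the next lemma, it is essential that $b$
does not depend on $\eta$ and that $C$ does not depend on $x$.

\begin{lemma}\label{lem:pole}
Let $\eta>\eta_*$ and $r<r_0$. There is a constant $C$ with the following
property. For every $x\in X_0$ with $\psi(x)>-\infty$, there is an
integer $d\geq1$ such that
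\[
Q_{\theta_\eta}(f)\geq\psi(x)+b\log(1+|f'(0)|^2)-C
\]
for all discs $f$ in $X(r)$ with $f(0)=x$ and $p\circ f=O(\zeta^d)$.
\end{lemma}

\begin{proof}
Take an extension of $\psi$ for an admissible number less than $\eta$ and
a radius larger than $r$. Regularize it by Theorem~\ref{thm:reg},
multiply it by $1-\sigma$ with $\sigma>0$ small, and add a constant. We
obtain $\Phi\in\PSH(X(r),\theta_\eta)$ such that $e^\Phi$ is continuous
and
\[
\Phi\leq C_2\ \text{ on }X(r),\qquad
\Phi\geq(1-\sigma)\psi+3\ \text{ on }X_0 .
\]
By \eqref{eq:Jensen}, every disc with center $x$ satisfies
\begin{equation}\label{eq:nopole}
Q_{\theta_\eta}(f)\geq\psi(x)-C_2 .
\end{equation}

\medskip
\noindent\textbf{Step 1: insert a pole at $x$.}
Using $X\simeq X_0\times\Delta$, regard $\psi$ as a function on $X$ that
does not depend on $t$. Let $B\subset X_0$ be a small ball around $x$ on
whose closure $\psi$ is finite. Choose $M>1/\sigma$ so large that
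$D=\{y\in X_0:\psi(y)>-M\}$ contains $\overline B$ and
\begin{equation}\label{eq:sphere}
\psi+b\ell_x>C_2-\sigma M\quad\text{on }\partial B\times\Delta_r .
\end{equation}
Along $\overline D$, the smooth form $\theta_\eta-bC_1\omega+\ddc\psi$ is
at least $(\eta-\eta_*)\omega$ on $T_{X_0}$. It becomes positive on $T_X$
when we add $N\ddc|t|^2$ with $N$ large. For a small $\tau>0$, the
function
\[
u_3=\psi+b\ell_x+N|t|^2
\]
is therefore $\theta_\eta$-psh near
$\overline D\times\overline\Delta_\tau$. By continuity we may also
arrange that $N\tau^2<1$ and that $\Phi\geq(1-\sigma)\psi+2$ on this set.
Then
\begin{equation}\label{eq:below}
u_3<\Phi-1+\sigma\psi\quad\text{on }\overline D\times\overline\Delta_\tau.
\end{equation}
Finally, choose $d$ with $\frac bd\log\tau^2\geq-1$. Consider three
$\theta_\eta$-psh functions on the following domains:
\[
\begin{array}{ll}
u_1=\Phi+\frac bd\log|t|^2&\text{on }X(r),\\[3pt]
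u_2=\Phi-\sigma M&\text{on }X(r)\setminus
(\overline B\times\overline\Delta_\tau),\\[3pt]
u_3&\text{on }D\times\Delta_\tau .
\end{array}
\]
Let $\Phi_x$ be, at each point, the largest of those defined there. At
each boundary point in $X(r)$ of its domain, $u_2$ or $u_3$ is strictly
smaller than another of the three functions, defined near that point:
\begin{itemize}
\item on $\overline D\times\partial\Delta_\tau$, we have
$u_2,u_3<\Phi-1\leq u_1$;
\item on $\partial B\times\Delta_\tau$, we have $u_2<u_3$ by
\eqref{eq:sphere};
\item on $\partial D\times\Delta_\tau$, we have $\psi=-M$, so $u_3<u_2$
by \eqref{eq:below}.
\end{itemize}
These inequalities persist nearby by continuity. Hence
$\Phi_x\in\PSH(X(r),\theta_\eta)$. Moreover $\Phi_x\leq\Phi\leq C_2$, and
$\Phi_x=\max(u_1,u_3)$ near $x$.

\medskip
\noindent\textbf{Step 2: apply Jensen's inequality.}
Let $f$ be as in the statement, with $f'(0)\neq0$. Since
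$p\circ f=O(\zeta^d)$, the function $\Phi_x\circ f-b\log|\zeta|^2$ is
bounded above near $0$. It thus extends across $0$ as an
$f^*\theta_\eta$-subharmonic function. As $\Phi_x\geq u_3$ near $x$, its
value at $0$ is at least $\psi(x)+b\log|f'(0)|^2-bC_1$. By
\eqref{eq:Jensen},
\[
Q_{\theta_\eta}(f)\geq\psi(x)+b\log|f'(0)|^2-bC_1-C_2 .
\]
Use this when $|f'(0)|\geq1$, and \eqref{eq:nopole} otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Define $\delta\in(0,1)$ by $(1-\delta)b=(2n+1)\delta$. Choose
$\eta>\eta_*$ with $(1-\delta)\eta<\eta_*$. We reach a contradiction by
showing that $(1-\delta)\eta$ is admissible. Fix $r<r_0$ and put
\[
\alpha=\theta_{(1-\delta)\eta}=(1-\delta)\theta_\eta+\delta\theta .
\]

Let $x\in X_0$ be a point to which Lemmas~\ref{lem:coercive}
and~\ref{lem:pole} both apply, and let $d$ be the corresponding integer.
Let $g$ be any closed disc with center $x$, and let $0<\eps\leq1$. Below,
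$C$ denotes constants independent of $x$, $g$ and $\eps$.

Consider the fixed center problem attached to the disc $g(\zeta^d)$. By
Lemma~\ref{lem:coercive}, $J_{\eps/2}$ is bounded below. So $J_\eps$ has
a minimizer $f$, and $p\circ f=O(\zeta^d)$. Write
$L=\log(1+|f'(0)|^2)$ and $A=A(f)$. Apply Lemma~\ref{lem:variation} with
$H$ a large fixed multiple of $\omega$. The Levi form of
$v\mapsto\log(1+|v|^2)$ in a direction $\xi$ is at least
$|\xi|^2/(1+|v|^2)^2$. Hence $\Box J_\eps(f^w)\geq0$ implies
\[
\delta e^{-2L}\sum_i|\xi_i(0)|_\omega^2\leq n+C\eps(1+A).
\]
By \eqref{eq:frame} and Hadamard's inequality,
\[
Q_\theta(f)\geq-2nL-n\log(1+\eps A)-C .
\]
Combining this with Lemma~\ref{lem:pole}, we get
\begin{align*}
J_\eps(f)&\geq(1-\delta)Q_{\theta_\eta}(f)+\delta Q_\theta(f)
-\delta L+\eps A\\
&\geq(1-\delta)\psi(x)+\big((1-\delta)b-(2n+1)\delta\big)L
+\eps A-n\log(1+\eps A)-C .
\end{align*}
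The coefficient of $L$ vanishes, and $y-n\log(1+y)$ is bounded below for
$y\geq0$. Thus $J_\eps(f)\geq\psi(x)-C$. Since $f$ is a minimizer,
\[
Q_\alpha(g)+\eps P\big(g(\zeta^d)\big)\geq J_\eps\big(g(\zeta^d)\big)
\geq\psi(x)-C .
\]
Let $\eps\to0$ and take the infimum over $g$. We obtain
$V_\alpha\geq\psi-C$ almost everywhere on $X_0$. By
Theorem~\ref{thm:Poletsky}, $V_\alpha$ is $\alpha$-psh. It is upper
semicontinuous and $e^\psi$ is continuous, so the inequality holds on all
of $X_0$. The function $V_\alpha+C$ shows that $(1-\delta)\eta$ is
admissible.
\end{proof}

\section{A Perron envelope of smooth supersolutions}\label{sec:Perron}

Theorem~\ref{thm:weights} gives no upper bound that is uniform in $\eta$.
We now construct a better extension. In this section $K_{X_0}$ is
pseudoeffective, $\eta>0$ is fixed, and all discs lie in $\Omega=X(3/4)$.
For a real $(1,1)$-form $\gamma$, let $\gamma_+$ be the positive part,
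relative to $\omega$, of its restriction to $T_{X/\Delta}$. Fix $C_0$
with $\det(\theta_\eta)_+<e^{C_0}$ on $\overline\Omega$.

\begin{definition}
A smooth function $h$ is a \emph{supersolution} at a point if at least
one of the two inequalities
\begin{equation}\label{eq:sub}
\theta_\eta+\ddc h\geq0\ \text{ on }T_X,\qquad
\det(\theta_\eta+\ddc h)\geq e^h
\end{equation}
fails there. A \emph{barrier} is a smooth function on $X$ that equals
$C_0$ outside a compact subset of $\Omega$ and is a supersolution at every
point of $\Omega$. We let $U_\eta$ be the infimum of all barriers,
restricted to $\Omega$.
\end{definition}

The constant $C_0$ is a barrier. Being a supersolution is an open
condition on the $2$-jet, and it is preserved when a positive constant is
added.

\begin{lemma}\label{lem:min}
Let $h$ be a barrier. Let $q$ be either a barrier, or a supersolution on
a closed ball $\overline B\subset\Omega$ with $q>h$ on $\partial B$. In
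the second case put $q=+\infty$ off $\overline B$. For every $\sigma>0$
there is a barrier that is at most $\min(h,q)+\sigma$.
\end{lemma}

\begin{proof}
By Sard's theorem, we can add to $q$ a constant in $(0,\sigma)$ so that
$0$ is a regular value of $g=h-q$. Take a smooth convex function $\chi$
with $\chi(y)=\max(y,0)$ for $|y|\geq1$ and $\chi''>0$ on $(-1,1)$. Put
\[
h_j=h-j^{-1}\chi(jg)\leq\min(h,q).
\]
For large $j$, this function equals $h$ outside a compact subset of
$\Omega$, respectively of $B$. With $\chi'$ and $\chi''$ evaluated at
$jg$,
\[
\theta_\eta+\ddc h_j=(1-\chi')(\theta_\eta+\ddc h)
+\chi'(\theta_\eta+\ddc q)
-j\chi''\,\tfrac{i}{2\pi}\partial g\wedge\bar\partial g .
\]
Suppose that $h_j$ satisfies \eqref{eq:sub} at a point $y_j\in\Omega$ for
infinitely many $j$. Then $|jg(y_j)|<1$, so a subsequence of $y_j$ tends
to a point $y$ with $g(y)=0$ and $dg(y)\neq0$. Semipositivity forces
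$j\chi''(jg(y_j))$ to stay bounded. Along a further subsequence,
$jg(y_j)$ thus tends to $-1$ or $1$, and $\chi'$ tends to $0$ or $1$.
Dropping the last term in the formula preserves both inequalities
\eqref{eq:sub}. In the limit, $h$ or $q$ satisfies \eqref{eq:sub} at $y$,
a contradiction.
\end{proof}

\begin{proposition}\label{prop:Perron}
If $U=U_\eta$ is not identically $-\infty$, then
$U\in\PSH(\Omega,\theta_\eta)$, and for almost every $t\in\Delta_{3/4}$,
\[
\det\big(\theta_\eta+\ddc(U|_{X_t})\big)\geq e^U
\quad\text{almost everywhere on }X_t .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: test functions.}
The function $U$ is upper semicontinuous. We claim that a smooth function
$q$ touching $U$ from above at $y$ satisfies \eqref{eq:sub} at $y$.
Otherwise, adding a small quadratic function to $q$, we get a
supersolution $q'$ on a small ball $\overline B$ around $y$ with $q'>U$
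on $\partial B$ and $q'(y)<U(y)$. By compactness and Lemma~\ref{lem:min},
some barrier is less than $q'$ on $\partial B$. The same lemma then gives
a barrier whose value at $y$ is less than $U(y)$, which is absurd.

The first inequality of \eqref{eq:sub}, for all such $q$, characterizes
$\theta_\eta$-psh functions \cite[Section 1]{EGZ}.

\medskip
\noindent\textbf{Step 2: pass to distributions.}
Work in a small chart $(z,t)$, and let $u$ be the sum of $U$ and a
potential of $\theta_\eta$. Put
$\mathcal L=\frac1n\sum a^{j\bar k}\partial_{z_j}\partial_{\bar z_k}$,
where $(a^{j\bar k})$ is a constant positive matrix of determinant $1$.
By Step 1, there is a smooth function $F>0$ such that
$\mathcal Lq\geq(Fe^q)^{1/n}$ wherever $q$ touches $u$ from above. The
same holds for the bounded function $\tilde u=\max(u,|z|^2-C)$ when $C$
is large.

The functions $u^\eps(y)=\sup_{y'}(\tilde u(y')-|y-y'|^2/\eps)$ are
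semiconvex and decrease to $\tilde u$. A function touching $u^\eps$ from
above at $y$ gives, by translation and addition of a constant, a function
touching $\tilde u$ from above at a point $y'$ with
$|y'-y|=O(\sqrt\eps)$ and $\tilde u(y')\geq u(y)$. Hence
$\mathcal Lu^\eps\geq(1-o(1))(Fe^u)^{1/n}$ wherever $u^\eps$ is twice
differentiable. By semiconvexity this holds almost everywhere, and then
in the sense of distributions. Letting $\eps\to0$ and $C\to\infty$, we
obtain $\mathcal Lu\geq(Fe^u)^{1/n}$.

The operator $\mathcal L$ contains no derivative in $t$. By Fubini's
theorem, the inequality holds on almost every fiber, simultaneously for a
countable dense set of matrices. Take absolutely continuous parts and
then the infimum over these matrices, as in \eqref{eq:linear}.
\end{proof}

The next comparison principle uses Theorem~\ref{thm:weights} only to know
that a certain infimum is finite.

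\begin{proposition}\label{prop:comparison}
Let $0\leq\eta_0<\eta$ and $\psi\in\PSH(X_0,\theta_{\eta_0})$. Suppose
that, for a constant $c>0$,
\[
e^\psi\leq c\leq\det(\theta_\eta+\ddc\psi)
\quad\text{almost everywhere on }X_0 .
\]
Then $U_\eta\geq\psi$ on $X_0$.
\end{proposition}

\begin{proof}
Let $h$ be a barrier, $\alpha=\theta_\eta+\ddc h$ and $V=V_\alpha$. For
discs with center in $X_0$, put
\[
J(f)=Q_\alpha(f)+(h-\psi)(f(0)),\qquad
I=\inf J=\inf_{\{\psi>-\infty\}}(V+h-\psi).
\]
The two infima agree by \eqref{eq:shrink}. If $\Phi$ is given by
Theorem~\ref{thm:weights}, then $\Phi-h$ is $\alpha$-psh and bounded
above. So $I$ is finite by \eqref{eq:Jensen}, and $V$ is $\alpha$-psh.
Since $V\leq0$, it suffices to prove that $I\geq0$.

\medskip
\noindent\textbf{Step 1: choose the metric $H$.}
The set $K=\{y\in\overline\Omega:\det\alpha_+\geq e^h\}$ is a compact
subset of $\Omega$. As $h$ is a barrier, $\alpha$ is nowhere semipositive
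on $K$. On the other hand, $\alpha\geq0$ wherever $V=0$, because such a
point is a maximum of the $\alpha$-psh function $V$. Hence $V<0$ on $K$,
and $V$ is bounded above by a negative constant on an open neighborhood
$K'$ of $K$. Choose a smooth metric $H>\alpha_+$ so close to $\alpha_+$
that $\det H\leq e^h$ on $\overline\Omega\setminus K'$. Then
\begin{equation}\label{eq:H}
\log\det H\leq h-CV\quad\text{on }\Omega .
\end{equation}
From now on, the constants $C$ may depend on $h$ and $H$, but not on the
number $\sigma$ below.

\medskip
\noindent\textbf{Step 2: choose the disc.}
Given $\sigma>0$, choose a closed disc $g$ and then $0<\eps\leq\sigma$
such that $J(g)+\eps P(g)<I+\sigma$. Let $f$ minimize $J_\eps=J+\eps P$
in the free center problem attached to $g$, and put $x=f(0)$. Then
$J(f)<I+\sigma$ and $\eps A(f)<\sigma$. By \eqref{eq:Jensen}, Fatou's
lemma and the upper semicontinuity of $V$,
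\begin{equation}\label{eq:contact}
-\mean{V(f)}\leq Q_\alpha(f)-V(x)\leq J(f)-I<\sigma .
\end{equation}

\medskip
\noindent\textbf{Step 3: move the center.}
Apply Lemma~\ref{lem:variation}, and put
$\Xi=|\xi_1\wedge\dots\wedge\xi_n|^2_\omega(0)$. The map
$w\mapsto f^w(0)$ is a chart of $X_0$ at $x$. Let $a$ be a potential of
$\theta_\eta$ in this chart. By minimality, the smooth function
\[
q(w)=(a+h)(f^w(0))+Q_\alpha(f^w)+\eps P(f^w)-J_\eps(f)
\]
touches the psh function $a+\psi$ from above at $0$. By the hypothesis on
$\psi$ and the arithmetic--geometric mean inequality, the measure
$\sum_i(a+\psi)_{w_i\bar w_i}$ dominates a continuous density whose value
at $0$ is $n(c\,\Xi)^{1/n}$. Comparing means over small spheres, and
using \eqref{eq:boxQ} and \eqref{eq:boxP}, we get
\[
n(c\,\Xi)^{1/n}\leq\Box q\leq n+C\eps(1+A(f))\leq n+2C\sigma .
\]
Thus $\log(c\,\Xi)\leq2C\sigma$. Now use $\psi(x)\leq\log c$, and then
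\eqref{eq:frame}, \eqref{eq:H} and \eqref{eq:contact}:
\begin{align*}
I+\sigma>J(f)&=Q_\theta(f)+\eta Q_\omega(f)+\mean{h(f)}-\psi(x)\\
&\geq\mean{(h-\log\det H)(f)}-\log(c\,\Xi)\geq-C'\sigma .
\end{align*}
Letting $\sigma\to0$ gives $I\geq0$.
\end{proof}

\section{Construction of the relative canonical metric}\label{sec:metric}

It remains to find a subsolution on $X_0$ whose size matches that of
$U_\eta$.

\begin{lemma}\label{lem:volume}
Let $\eta>0$ and $U\in\PSH(X(3/4),\theta_\eta)$. There are a number
$v\geq0$ and a function $u\in\PSH(X_0,\theta_{2\eta})$ such that
$\det(\theta_{2\eta}+\ddc u)\geq v$ almost everywhere and
\[
\int_{X_t}\det\big(\theta_\eta+\ddc(U|_{X_t})\big)\,\omega^n\leq v
\quad\text{for almost every }t\in\Delta_{1/2}.
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:reg}, choose $U'\in\PSH(X(2/3),\theta_{2\eta})$ with
analytic singularities and $U'\geq U$. By Hironaka's theorem, there is a
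finite composition $\mu:Z\to X(1/2)$ of blow-ups with smooth centers such
that
\[
\mu^*(\theta_{2\eta}+\ddc U')=S+[D].
\]
Here $D$ is an effective real divisor and $S$ is a closed positive
current with locally bounded potentials. For $t$ outside a finite set,
the fiber $Z_t$ is a K\"ahler manifold, it is not contained in $D$, and
$\mu_t:Z_t\to X_t$ is a modification. The class $\{S_t\}$ of $S|_{Z_t}$
is nef, since the potentials are bounded \cite{Dem92}. The number
$v=\{S_t\}^n$ does not depend on $t$, since these fibers are homologous.

If $U|_{X_t}\not\equiv-\infty$, the current
$\mu_t^*(\theta_{2\eta}+\ddc(U|_{X_t}))-[D_t]$ lies in $\{S_t\}$. It is
positive because $U\leq U'$. Theorem~\ref{thm:mass}(1) now gives the
integral bound.

By Theorem~\ref{thm:mass}(2), there are K\"ahler forms $R_t$ on $Z_t$, in
classes arbitrarily close to $\{S_t\}$, with
$R_t^n\geq v\,\mu_t^*\omega^n$. The closed positive currents
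$T_t=\mu_{t*}(R_t+[D_t])$ satisfy $\det T_t\geq v$. We choose them so
that their classes in $H^2(X_t,\RR)\simeq H^2(X_0,\RR)$ tend to
$\{\theta_{2\eta}\}$ as $t\to0$. Their masses are then bounded. Under the
identification $X_t\simeq X_0$, a subsequence converges weakly to a closed
positive $(1,1)$-current $\theta_{2\eta}+\ddc u$ on $X_0$. The linear
inequalities \eqref{eq:linear} pass to the limit, because every metric
$a$ of determinant $1$ on $X_0$ extends smoothly to such metrics on the
nearby fibers.
\end{proof}

\begin{theorem}\label{thm:metric}
Assume that $K_{X_0}$ is pseudoeffective. There are
$\Psi\in\PSH(X(1/4),\theta)$ and $u\in\PSH(X_0,\theta)$ such that, for
every nonpositive $\varphi\in\PSH(X_0,\theta)$ and every $0<\delta<1/2$,
\[
\Psi\geq(1-\delta)\varphi+\delta u+n\log\delta
\quad\text{almost everywhere on }X_0 .
\]
\end{theorem}

\begin{proof}
Let $0<\eta\leq1$. Proposition~\ref{prop:comparison}, applied to
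$\varphi+n\log\eta$ with $c=\eta^n$, shows that
$U_\eta\not\equiv-\infty$. Let $v_\eta$ and $u_\eta$ be given by
Lemma~\ref{lem:volume} for $U_\eta$, with $\sup u_\eta=0$. By
Proposition~\ref{prop:Perron},
\[
\int_{X_t}e^{U_\eta}\omega^n\leq v_\eta
\quad\text{for almost every }t\in\Delta_{1/2}.
\]
In particular $v_\eta>0$. Integrate in $t$, and apply the submean
inequality in charts of $X$. This gives a constant $C$, independent of
$\eta$, such that
\[
\Psi_\eta:=U_\eta-\log v_\eta\leq C\quad\text{on }X(1/4).
\]

Next, the function
$\psi=(1-\delta)\varphi+\delta u_\eta+\log(\delta^nv_\eta)$ satisfies
\[
\theta_{2\delta\eta}+\ddc\psi\geq
\delta(\theta_{2\eta}+\ddc u_\eta)\geq0 .
\]
So Proposition~\ref{prop:comparison} applies with $\eta_0=2\delta\eta$
and $c=\delta^nv_\eta$. It yields
\[
\Psi_\eta\geq(1-\delta)\varphi+\delta u_\eta+n\log\delta
\quad\text{on }X_0 .
\]

Choose $\eta_j\downarrow0$ such that $u_{\eta_j}$ converges, in $L^1$ and
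almost everywhere, to some $u\in\PSH(X_0,\theta)$. Let $\Psi$ be the
decreasing limit of $(\sup_{j\geq N}\Psi_{\eta_j})^*$ as $N\to\infty$,
where the star denotes upper semicontinuous regularization on $X(1/4)$.
Then $\Psi\geq\limsup_j\Psi_{\eta_j}$, which gives the stated inequality.
In particular $\Psi\not\equiv-\infty$. It is $\theta_{\eta_N}$-psh for
every $N$, hence $\theta$-psh.
\end{proof}

\section{Extension of pluricanonical sections}\label{sec:extension}

\begin{theorem}[=Theorem~\ref{thm:main}]\label{thm:final}
Let $m\geq1$ and $t_0\in\Delta$. Every $s\in H^0(X_{t_0},mK_{X_{t_0}})$
is the restriction of an element of $H^0(X,mK_X)$, and
$\dim H^0(X_t,mK_{X_t})$ does not depend on $t$.
\end{theorem}

\begin{proof}
An automorphism of $\Delta$ changes the restriction map by a nonzero
factor, so we may take $t_0=0$. Assume that $s\neq0$, and scale it so
that $\varphi=\frac1m\log|s|_\omega^2\leq0$. Then
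$\varphi\in\PSH(X_0,\theta)$, and Theorem~\ref{thm:metric} applies. For
$0<\delta<1/2$, we have almost everywhere on $X_0$
\[
|s|^2_\omega e^{-(m-1)\Psi}
\leq C_\delta\,e^{(m-(m-1)(1-\delta))\varphi}e^{-(m-1)\delta u}
\leq C_\delta\,e^{-(m-1)\delta u}.
\]
By Skoda's theorem \cite{Sko}, the last function is integrable when
$\delta$ is small. Apply Theorem~\ref{thm:OT} to
$L=(m-1)K_{X/\Delta}\simeq(m-1)K_X$, with the metric induced by $\omega$
multiplied by $e^{-(m-1)\Psi}$. It extends $s$ to $X(1/4)$.

The sheaf $\mathcal F=p_*\OO_X(mK_X)$ is coherent by Grauert's theorem.
It is torsion free, hence locally free on $\Delta$. The restriction map
\[
\mathcal F_0/t\mathcal F_0\longrightarrow H^0(X_0,mK_{X_0})
\]
is injective, since a section that vanishes on $X_0$ is divisible by $t$.
We have just shown that it is surjective. By Cartan's Theorem B, every
element of $\mathcal F_0/t\mathcal F_0$ comes from
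$H^0(\Delta,\mathcal F)=H^0(X,mK_X)$. So $s$ extends to all of $X$.
Finally, the $m$-th plurigenus of each fiber equals the rank of
$\mathcal F$.
\end{proof}

\medskip
\noindent\textbf{AI Disclosure.} This paper was written by an AI system.

\begin{thebibliography}{DNWZ26}

\bibitem[Bou02]{Bou02} S. Boucksom, \emph{On the volume of a line
bundle}, Internat. J. Math. \textbf{13} (2002), 1043--1063.

\bibitem[Cao17]{Cao} J. Cao, \emph{Ohsawa--Takegoshi extension theorem
for compact K\"ahler manifolds and applications}, in Complex and
Symplectic Geometry, Springer INdAM Ser. \textbf{21}, 2017, 19--38.

\bibitem[CP20]{CP20} J. Cao and M. P\u aun, \emph{On extension of
pluricanonical forms defined on the central fiber of a K\"ahler family},
preprint, 2020.

\bibitem[CRW26]{CRW} J. Chen, S. Rao and K. Wang, \emph{Matsumura's
extension problem for pluricanonical forms in K\"ahler families I: the
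smooth and essentially Moishezon cases}, arXiv:2609.40040.

\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed
positive currents and intersection theory}, J. Algebraic Geom.
\textbf{1} (1992), 361--409.

\bibitem[DP04]{DP} J.-P. Demailly and M. P\u aun, \emph{Numerical
characterization of the K\"ahler cone of a compact K\"ahler manifold},
Ann. of Math. \textbf{159} (2004), 1247--1274.

\bibitem[DNWZ26]{DNWZ} F. Deng, J. Ning, Z. Wang and X. Zhou,
\emph{Invariance of plurigenera for K\"ahler families with nef canonical
bundles}, arXiv:2609.37804.

\bibitem[EGZ11]{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi,
\emph{Viscosity solutions to degenerate complex Monge--Amp\`ere
equations}, Comm. Pure Appl. Math. \textbf{64} (2011), 1059--1094.

\bibitem[For07]{For} F. Forstneri\v c, \emph{Manifolds of holomorphic
mappings from strongly pseudoconvex domains}, Asian J. Math.
\textbf{11} (2007), 113--126.

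\bibitem[HX26]{HX} C. Hacon and L. Xie, \emph{On the K\"ahler MMP and the
transcendental base-point-free theorem}, arXiv:2607.24986.

\bibitem[HL26]{HL} Z. Hu and K. Liu, \emph{Invariance of log plurigenera
in families of compact K\"ahler manifolds}, arXiv:2611.34933.

\bibitem[Iwa26]{Iwai} M. Iwai, \emph{An exposition of Kobayashi's
canonical ampleness conjecture}, arXiv:2611.35597.

\bibitem[Lev83]{Lev83} M. Levine, \emph{Pluri-canonical divisors on
K\"ahler manifolds}, Invent. Math. \textbf{74} (1983), 293--303.

\bibitem[LPWZ26]{LPWZ} Y. Li, M. P\u aun, Z. Wang and X. Zhou, \emph{Psh
variation of singular K\"ahler--Einstein metrics and invariance of
plurigenera for smooth K\"ahler families}, arXiv:2610.07826.

\bibitem[LSWZ26]{LSWZ} Y. Li, H. Sun, Z. Wang and X. Zhou, \emph{Disc
functionals and rational curves}, arXiv:2611.30833.

\bibitem[LW26]{LW} K. Liu and X. Wan, \emph{Invariance of logarithmic
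plurigenera and adjoint volumes in K\"ahler families}, arXiv:2610.26519.

\bibitem[Mag12]{Mag} B. S. Magn\'usson, \emph{Extremal
$\omega$-plurisubharmonic functions as envelopes of disc functionals:
generalization and applications to the local theory}, Math. Scand.
\textbf{111} (2012), 296--319.

\bibitem[MS12]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic Curves
and Symplectic Topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[Mor79]{Mor79} S. Mori, \emph{Projective manifolds with ample
tangent bundles}, Ann. of Math. \textbf{110} (1979), 593--606.

\bibitem[OAI26]{OAI} OpenAI, \emph{Canonical ampleness of compact
hyperbolic K\"ahler manifolds}, preprint, September 2026,
\texttt{github.com/openai/math}.

\bibitem[Pau07]{Pau07} M. P\u aun, \emph{Siu's invariance of plurigenera:
a one-tower proof}, J. Differential Geom. \textbf{76} (2007), 485--493.

\bibitem[Pol93]{Pol} E. A. Poletsky, \emph{Holomorphic currents}, Indiana
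Univ. Math. J. \textbf{42} (1993), 85--144.

\bibitem[QZZ26]{QZZ} C. Qing, X. Zhou and L. Zhu, \emph{Extension of
twisted pluricanonical sections on smooth K\"ahler families},
arXiv:2612.49095.

\bibitem[Ros03]{Ros} J.-P. Rosay, \emph{Poletsky theory of disks on
holomorphic manifolds}, Indiana Univ. Math. J. \textbf{52} (2003),
157--169.

\bibitem[Siu98]{Siu98} Y.-T. Siu, \emph{Invariance of plurigenera},
Invent. Math. \textbf{134} (1998), 661--673.

\bibitem[Siu02a]{Siu02a} Y.-T. Siu, \emph{Extension of twisted
pluricanonical sections with plurisubharmonic weight and invariance of
semipositively twisted plurigenera for manifolds not necessarily of
general type}, in Complex Geometry (G\"ottingen, 2000), Springer, 2002,
223--277.

\bibitem[Siu02b]{Siu02b} Y.-T. Siu, \emph{Some recent transcendental
techniques in algebraic and complex geometry}, Proc. ICM (Beijing, 2002),
Vol. I, 439--448.

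\bibitem[Sko72]{Sko} H. Skoda, \emph{Sous-ensembles analytiques d'ordre
fini ou infini dans $\CC^n$}, Bull. Soc. Math. France \textbf{100}
(1972), 353--408.

\bibitem[WM57]{WM} N. Wiener and P. Masani, \emph{The prediction theory
of multivariate stochastic processes, I}, Acta Math. \textbf{98} (1957),
111--150.

\bibitem[Yau78]{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact
K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm.
Pure Appl. Math. \textbf{31} (1978), 339--411.

\bibitem[ZZ18]{ZZ} X. Zhou and L. Zhu, \emph{An optimal $L^2$ extension
theorem on weakly pseudoconvex K\"ahler manifolds}, J. Differential Geom.
\textbf{110} (2018), 135--186.

\end{thebibliography}

\end{document}
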